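\documentclass[reqno]{amsart}
\usepackage[textwidth=16.1cm]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\di}{\,\mathrm d}
\newcommand{\ez}{\mathbf e_3}
\newcommand{\jq}{\langle q\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\step}[2]{\smallskip\noindent\textit{Step #1 (#2):}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{Finite-time pinch-off of a viscous thread in three-dimensional Stokes flow}
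\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that surface tension breaks a viscous liquid thread in finite time. The model is the free boundary problem for the three-dimensional Stokes equations, without any long-wave approximation. Given a smooth periodic profile with a unique nondegenerate minimum, every sufficiently slender axisymmetric thread with this profile stays smooth until its radius vanishes at exactly one point per period. The neck converges to the self-similar solution predicted by Papageorgiou \cite{Pap}. The main difficulty is to justify a dimension reduction up to the singular time. For this we use a cellwise Korn inequality on thin domains, with a constant independent of the local radius.
\end{abstract}

\maketitle

\section{Introduction}

The breakup of a liquid thread into drops is one of the most familiar singularities in continuum mechanics. Its onset is explained by the linear instability of a long cylinder, found by {\sc Plateau} and analyzed for viscous liquids by {\sc Rayleigh} \cite{Ray}. Its final stage is usually described by one-dimensional models, obtained by a formal expansion in the slenderness of the neck, see \cite{EggRMP,EFbook}. In this work we show that the three-dimensional equations of a very viscous liquid do develop this singularity, and that the one-dimensional model describes it correctly.

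We consider a liquid of viscosity $\nu>0$ and surface tension $\gamma>0$ in a moving domain $\Omega(t)$. Inertia and the surrounding medium are neglected. The \emph{velocity} $u$ and the \emph{pressure} $\mathsf p$ then satisfy
\begin{equation}\label{stokes}
\diver\mathsf T=0,\quad \diver u=0\quad\text{in }\Omega(t),\qquad
\mathsf Tn=-\gamma\mathcal Kn\quad\text{on }\pl\Omega(t),
\end{equation}
and $\pl\Omega(t)$ moves with normal velocity $u\cdot n$. Here $\mathsf T=2\nu\sym\nabla u-\mathsf p\,\mathbf{Id}$ is the \emph{stress tensor}, $n$ is the outer normal, and $\mathcal K$ is the sum of the principal curvatures. For an axisymmetric thread of radius $h$, the formal slender-body limit of \eqref{stokes} reads, in Lagrangian coordinates,
\begin{equation}\label{oneD}
\pl_th=\frac{\gamma}{6\nu}\Big(1-\frac{\lambda(t)}{h}\Big),
\end{equation}
where $\pi\gamma\lambda$ is the \emph{tension} that keeps the length of the thread fixed.

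Breakup for \eqref{oneD} was established by {\sc Renardy} \cite{Ren94,Ren01}. {\sc Papageorgiou} \cite{Pap} found a self-similar solution whose minimal radius is $0.0709\,\frac\gamma\nu(T-t)$ and whose neck has length of order $(T-t)^{0.175}$. Further self-similar solutions were found in \cite{BLS}, and their linear stability within the reduced model was studied by {\sc Eggers} \cite{EggStab}. Papageorgiou's law is supported by simulations of \eqref{stokes} \cite{Poz} and is used to measure viscosities \cite{MT}.

Much less is known rigorously about the full problem. Short-time existence for drops is classical, see e.g.\ \cite{GP}. The splash singularities of \cite{CCFGG,CS} for the Navier--Stokes equations are of a different nature, since there two parts of the liquid collide. To the best of our knowledge, neither pinch-off nor the validity of Papageorgiou's law has been proved for \eqref{stokes}.

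Theorem~\ref{main} below establishes both, for periodic threads of initial radius $H(\eps z)$ with $\eps$ small. The profile $H$ is any smooth positive function with a unique nondegenerate minimum. It need not be even or close to a self-similar shape. In particular, there are arbitrarily small smooth perturbations of the infinite cylinder which break in finite time. The fixed period supplies the tension; for isolated drops, see \cite{EFdrop}. We do not treat inertia, which is expected to lead to a different profile \cite{Egg93}.

Our starting point is an idea of {\sc Badal, Friedrich, and Machill} \cite{BFM}, who derive a plate theory for viscous solids. To control strain rates by the dissipation, they prove a Korn inequality with variable coefficients on cells whose size equals the thickness, as in \cite{FJM}. Each cell carries a skew-symmetric matrix, and the constant degenerates with the thickness only because these matrices differ from cell to cell. We use cells whose size equals the \emph{local} radius of the thread. Axial symmetry forces all the matrices to vanish, and so the estimate stays uniform while the neck collapses. Combined with exponential weights, in the spirit of Saint-Venant's principle \cite{Tou}, it shows that \eqref{oneD} holds up to an error of the size of the local slope.

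Two further difficulties arise. First, the tension depends nonlocally on the shape, so we need a description of \eqref{oneD} which survives perturbations. We compare the solution with the explicit profiles known from \cite{Pap,EggRMP} and find quantities that are monotone along particles. This reduces the asymptotics to the iteration of a scalar map, and no spectral analysis is required. Second, the error depends on higher derivatives of $h$ than \eqref{oneD} controls. We recover them by an energy estimate of high order, in which surface tension has a good sign and a time-dependent weight dominates the Rayleigh--Plateau instability. The damping of high derivatives near a self-similar singularity is a known mechanism, see e.g.\ \cite{BSV,OP}.

Section~\ref{sec:model} contains the setting and the main result. In Section~\ref{sec:korn} we prove the Korn inequality and estimate the error in \eqref{oneD}. Section~\ref{sec:1d} treats perturbations of the one-dimensional model, and Section~\ref{sec:proof} combines these results.

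\section{The model and main results}\label{sec:model}

\subsection*{Notation}
We write $\T_L=\R/L\Z$, $\jq=(1+q^2)^{1/2}$, and $\D$ for the unit disc in $\R^2$. For $b>1$ we let $b^\sharp=b/(b-1)$. A scalar or vector field is called \emph{axisymmetric} if it is invariant, respectively equivariant, under $\diag(O,1)$ for all $O\in O(2)$. Such a vector field $u$ has only a radial component $u_r$ and an axial component $u_3$. In integrals over the axial variable alone, these symbols denote traces on the lateral boundary. Constants $c,C>0$ may change from line to line.

\subsection{The three-dimensional setting}
After rescaling time, velocity and pressure, we assume $\nu=1$ and $\gamma=6$ except in the statement of Theorem~\ref{main}. Let
\[
\Omega(t)=\{(x_\perp,z)\in\R^2\times\T_L: |x_\perp|<h(t,z)\},\qquad q=\pl_zh .
\]
By the first variation of the area, an axisymmetric pair $(u,\mathsf p)$ solves \eqref{stokes} if and only if $\diver u=0$ and
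\begin{equation}\label{weak}
\int_{\Omega(t)}\mathsf T:\nabla\phi
=-12\pi\int_{\T_L}\Big(\jq\phi_r+\frac h{\jq}\big(q\,\pl_z\phi_r+\pl_z\phi_3\big)\Big)\di z
\end{equation}
for all smooth axisymmetric $\phi$. This determines $u$ up to a multiple of $\ez$. We fix it by $\int\bar u\di z=0$, where $\bar u(z)$ is the mean of $u_3$ over the cross-section. The evolution law is
\begin{equation}\label{evol}
\pl_th=\mathcal G(h):=(u_r-qu_3)|_{|x_\perp|=h}.
\end{equation}
If $h$ is smooth, then so are $u$ and $\mathsf p$, by elliptic regularity.

\begin{proposition}[Local existence]\label{local}
For each smooth positive initial radius, \eqref{evol} has a unique maximal positive solution $h\in C^\infty([0,T)\times\T_L)$. If $T<\infty$, then $\|h(t)\|_{H^4}+\|1/h(t)\|_{L^\infty}$ is unbounded on $[0,T)$.
\end{proposition}

Results of this kind are standard. A proof for the present geometry is included in Section~\ref{sec:local}.

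\subsection{Rescaling to a fixed cross-section}
At a fixed time, we measure axial length in units of the local radius. Thus we introduce $\zeta\in\T_\Lambda$ by $\mathrm d\zeta=\mathrm dz/h$ and write $\pl=\pl_\zeta$, so that $q=\pl\log h$. On $\mathcal C=\D\times\T_\Lambda$ we define $Y=(a,V,P)$ by
\[
a=\pl\bar u,\qquad V(\xi,\zeta)=u(h\xi,z)-\bar u\,\ez,\qquad P(\xi,\zeta)=h\,\mathsf p(h\xi,z).
\]
This triple belongs to the space $X$ of axisymmetric $(a,V,P)\in L^2(\T_\Lambda)\times H^1(\mathcal C;\R^3)\times L^2(\mathcal C)$ with $\int_\D V_3\di\xi=0$ for a.e.\ $\zeta$. For $Y\in X$ we set
\[
G_q(Y)=a\,\ez\otimes\ez+\nabla V-q\,(\xi\cdot\nabla_\xi V)\otimes\ez,\qquad
\Sigma_q(Y)=2\sym G_q(Y)-P\,\mathbf{Id},
\]
and $N(Y)=(V_r-qV_3)|_{|\xi|=1}$. For the solution we have $h\nabla u=G_q(Y)$ and $h\mathsf T=\Sigma_q(Y)$.

Testing \eqref{weak} with fields $\phi(z)\ez$ shows that
\[
h\Big(\int_\D\Sigma_q(Y)_{33}\di\xi+\frac{12\pi}{\jq}\Big)=:6\pi\lambda
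\]
does not depend on $\zeta$. We multiply this identity by $\hat a/h$, integrate, and add \eqref{weak} for $\phi=\hat V/h$. For all $\hat Y=(\hat a,\hat V,\hat P)\in X$ this gives
\begin{equation}\label{resc}
\langle\cL_qY,\hat Y\rangle=6\pi\int\frac\lambda h\,\hat a\di\zeta
-12\pi\int\frac{\hat a+N(\hat Y)+q\,\pl\hat V_r+\pl\hat V_3}{\jq}\di\zeta,
\end{equation}
where derivatives of traces are understood in the sense of distributions and
\[
\langle\cL_qY,\hat Y\rangle:=\int_{\mathcal C}\Sigma_q(Y):\big(G_q(\hat Y)-q\hat V\otimes\ez\big)+\hat P\tr G_q(Y).
\]

Integrating $\tr G_q(Y)=0$ over $\D$ yields $N(Y)=-a/2$. Hence \eqref{evol} becomes $(\pl_t+\bar u\pl_z)h=-a/2=-\frac h2\pl_z\bar u$, and the flow of $\bar u$ preserves $h^2\mathrm dz$. Now let $L=1/\eps$ and $h(0,z)=H(\eps z)$, where $H$ has period one. We label the trajectory starting at $z$ by $s=\int_0^{\eps z}H^2$. The label ranges over a circle $\T$, and neither $\T$ nor the initial radius $h_0(s)$ depends on $\eps$. Keeping the letter $h$ for the radius as a function of $(t,s)$, we obtain
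\begin{equation}\label{lagr}
\pl_th=1-\frac\lambda h+\cE,\qquad \int_\T h^{-2}\di s=1,\qquad \pl_sz=\frac1{\eps h^2},\qquad \pl=\eps h^3\pl_s,
\end{equation}
where $\cE:=-a/2-1+\lambda/h$ is the \emph{error of the dimension reduction}. These identities are exact.

\subsection{The one-dimensional model}
For $b\in[1,5)$ and $f\ge1$ we define
\begin{equation}\label{defPhi}
y_b(f)=(f-1)^{1/2}\Big(\frac{f+b}{1+b}\Big)^{b/2},\qquad
\Phi(b)=\frac{3\int_1^\infty f^{-4}y_b(f)\di f}{4\int_1^\infty f^{-5}y_b(f)\di f}.
\end{equation}
Let $\cE=0$ and $m=\min h$. A self-similar neck with $\lambda/m=b^\sharp$ has $|s|$ proportional to $y_b(h/m)$, while for this shape the length constraint requires $\lambda/m=\Phi(b)$. By Lemma~\ref{map} below, the equation $\Phi(b)=b^\sharp$ has a unique solution $b_*$, and $3<b_*<3.52$. \emph{Papageorgiou's profile} is the even function $\mathcal P\colon\R\to[1,\infty)$ given by
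\[
|Z|=\int_1^{\mathcal P(Z)}f^{-2}\,y_{b_*}'(f)\di f .
\]

\subsection{Main result}

\begin{theorem}[Finite-time pinch-off]\label{main}
Let $H\in C^\infty(\T_1)$ be positive, attain its minimum only at $0$, and satisfy $H''(0)>0$. There are $\eps_0,C>0$ such that for $0<\eps\le\eps_0$ the maximal solution of \eqref{stokes}, \eqref{evol} with period $1/\eps$ and $h(0,z)=H(\eps z)$ has a finite lifespan $T$ and the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $t<T$ we have $|\pl_zh|\le C\eps$, and $h(t,\cdot)$ attains its minimum $m(t)$ at a single point $z_*(t)$, where $\pl_z^2h>0$. As $t\to T$, $h(t,\cdot)$ converges uniformly to a Lipschitz function with exactly one zero in $\T_{1/\eps}$.
\item The minimal radius satisfies
\[
\lim_{t\to T}\frac{m(t)}{T-t}=\frac{1}{6(b_*-1)}\,\frac\gamma\nu .
\]
\item Let $\ell(t)=\big(2m(t)/\pl_z^2h(t,z_*(t))\big)^{1/2}$. As $t\to T$, we have $\ell(t)=(T-t)^{(b_*-3)/2+o(1)}$ and
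\[
\frac{h(t,z_*(t)+\ell(t)Z)}{m(t)}\to\mathcal P(Z)\qquad\text{locally uniformly in }Z\in\R .
\]
\end{enumerate}
\end{theorem}

The constants $0.0709$ and $0.175$ of \cite{Pap} correspond to $b_*\approx3.35$. This numerical value is not used in the proof.

\section{Korn's inequality on thin threads}\label{sec:korn}

In Sections~\ref{sec:w} and \ref{sec:err} we assume $\Lambda\ge1$, and no constant depends on $\Lambda$. We write $\|\cdot\|$ for the norm of $L^2(\T_\Lambda)$. For $Y\in X$ we define the function $|Y|$ on $\T_\Lambda$ by
\[
|Y|^2=a^2+\int_\D\big(|V|^2+|\nabla V|^2+P^2\big)\di\xi,
\]
and we let $\|Y\|$ be its $L^2$-norm. The lateral traces of $V$ are pointwise bounded by $C|Y|$. For a functional $F$ on $X$, the notation $F\prec f$ means that $|F(\hat Y)|\le\int f|\hat Y|\di\zeta$ for all $\hat Y\in X$.

\subsection{Weighted estimates}\label{sec:w}

\begin{lemma}[Uniform Korn inequality]\label{korn}
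There is an absolute constant $C$ such that every $Y=(a,V,P)\in X$ satisfies
\[
\|(a,V,0)\|\le C\|\sym G_0(Y)\|_{L^2(\mathcal C)}.
\]
Moreover, there is $Y_P=(\alpha,W,0)\in X$ with $W=0$ on $\pl\mathcal C$, $\tr G_0(Y_P)=P$, and $\|Y_P\|\le C\|P\|_{L^2(\mathcal C)}$.
\end{lemma}

\begin{proof}
We divide $\mathcal C$ into cells $\D\times I$ with $1\le|I|\le2$. On a cell we have $G_0(Y)=\nabla U$ for the axisymmetric field $U=V+(\int a\di\zeta)\ez$. Korn's second inequality gives $\|\nabla U-A_I\|_{L^2}\le C\|\sym\nabla U\|_{L^2}$, where $A_I$ is the mean of the skew-symmetric part of $\nabla U$. This matrix commutes with $\diag(O,1)$ for all $O\in O(2)$, so $A_I=0$. Furthermore, $a$ is the cross-sectional mean of $\pl U_3$, and $V$ has mean zero on each cross-section. Poincar\'e's inequality on $\D$ and summation over the cells prove the first claim.

For the second claim, let $\alpha$ be the cross-sectional mean of $P$. On each cell, Bogovski\u\i's theorem gives $W\in H^1_0$ with $\diver W=P-\alpha$ and $\|W\|_{H^1}\le C\|P\|_{L^2}$. Averaging over $O(2)$ makes $W$ axisymmetric. Finally, $\pl\int_\D W_3=\int_\D(P-\alpha)=0$, and hence $\int_\D W_3=0$.
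\end{proof}

The leading part of the linearized surface tension is the functional
\[
\mathcal S_v(\hat Y)=-12\pi\int\jq^{-3}\,v\,\pl N(\hat Y)\di\zeta .
\]

\begin{lemma}[Weighted energy estimate]\label{lin}
There are absolute constants $\eps_1,c,C>0$ with the following property. Let $q$, $v$ and $Y\in X$ be smooth, let $\omega>0$ be Lipschitz, and assume $|q|+|\pl q|\le\eps_1$ and $|\pl\log\omega|\le\eps_1$. If $\cL_qY=\mathcal S_v+F$ with $F\prec f$, then
\[
c\,\|\omega|Y|\|^2+\int\omega^2v\,\pl N(Y)\di\zeta\le C\|\omega f\|^2+C\|\omega v\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\tilde\omega=\omega\jq^{3/2}$ and $\tilde Y=\tilde\omega Y=(\tilde a,\tilde V,\tilde P)$. Then $\tilde Y\in X$, and $|\tilde Y|$ is comparable to $\omega|Y|$. Set $\hat Y=\tilde Y-\tau Y_{\tilde P}$. For a small absolute constant $\tau>0$, Lemma~\ref{korn} gives
\[
\langle\cL_0\tilde Y,\hat Y\rangle=\int_{\mathcal C}2|\sym G_0(\tilde Y)|^2+\tau\tilde P^2-2\tau\sym G_0(\tilde Y):G_0(Y_{\tilde P})\ge c\|\tilde Y\|^2 .
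\]
Every term of $\langle\cL_qY,\tilde\omega\hat Y\rangle-\langle\cL_0\tilde Y,\hat Y\rangle$ contains a factor $q$ or $\pl\log\tilde\omega$. This difference is therefore bounded by $C\eps_1\|\tilde Y\|^2$. Next, $|F(\tilde\omega\hat Y)|\le C\|\omega f\|\|\tilde Y\|$. Since $N(Y_{\tilde P})=0$, we also have
\[
\mathcal S_v(\tilde\omega\hat Y)=-12\pi\int\jq^{-3}v\,\pl\big(\tilde\omega^2N(Y)\big)\di\zeta
\le-12\pi\int\omega^2v\,\pl N(Y)\di\zeta+C\|\omega v\|\|\tilde Y\| .
\]
The claim follows from Young's inequality if $\eps_1$ is small.
\end{proof}

\subsection{The error of the dimension reduction}\label{sec:err}
In the next statement, $\sigma$ is the local size of the slope and $1/\delta$ is the length in $\zeta$ over which the slope varies.

\begin{proposition}[Error estimate]\label{error}
Let $k\ge6$ be an integer and $K\ge1$. There are $\delta_0,C>0$, depending only on $k$ and $K$, such that the following holds. Consider a smooth solution of \eqref{resc} with $|\lambda|/h\le M$ for some $M\ge1$. Let $\sigma,\delta,\omega$ be positive Lipschitz functions with $\sigma\le\delta\le\delta_0$ and
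\begin{equation}\label{slow}
|\pl\log\sigma|,\ |\pl\log\delta|,\ |\pl\log\omega|\le K\delta,\qquad
|\pl^jq|\le K\sigma\delta^j\quad(0\le j\le k-2).
\end{equation}
Then
\begin{equation}\label{errlow}
|\pl^j\cE|\le CM\sigma\delta^j\qquad(j=0,1,2).
\end{equation}
Moreover, with $v=\pl^{k-1}q$, $\Pi=\|\omega\sigma^2\delta^{k-2}\|$, and absolute constants $c_0,C_0>0$,
\begin{equation}\label{errtop}
\int\omega^2v\,\pl^k\cE\di\zeta+c_0\sum_{j=0}^{k-1}\|\omega\sigma\delta^{k-2-j}\pl^j\cE\|^2\le C_0M^2\|\omega v\|^2+CM^2\Pi^2 .
\end{equation}
\end{proposition}

It will be essential that $C_0$ does not depend on $k$.

\begin{proof}
We first subtract the flow in a straight cylinder. We then estimate the derivatives of the remainder up to order $k-2$, and finally the derivative of order $k-1$. Throughout, $C_0$ denotes absolute constants.

\step{1}{The remainder} Let $\mu=\lambda/h$, so that $\pl\mu=-q\mu$, and let
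\[
Y^0=\big(2(\mu-1),\ (1-\mu)(\xi,0),\ 8-2\mu\big),\qquad Z=Y-Y^0 .
\]
The first component of $Z$ is $-2\cE$, and $N(Z)=\cE$. In particular, $|\pl^j\cE|\le|\pl^jZ|$ for all $j$. We compute $\tr G_q(Y^0)=0$ and
\[
\Sigma_q(Y^0)=\diag(-6,-6,6\mu-12)+2q(2\mu-1)\sym\big((\xi,0)\otimes\ez\big).
\]
As $\int_\D\hat V_3=0$, the diagonal matrix tested with $G_0(\hat Y)$ gives $\int\big(6\pi\mu\hat a-12\pi(\hat a+\hat V_r)\big)\di\zeta$. Comparing with \eqref{resc}, we find $\cL_qZ=\mathcal R$, where
\begin{equation}\label{res}
\mathcal R(\hat Y)=-12\pi\int\Big(\frac q{\jq}\pl\hat V_r+\Big(\frac1{\jq}-1\Big)\pl\hat V_3\Big)\di\zeta+\sum_l\int c_l\,\Gamma_l(\hat Y)\di\zeta .
\end{equation}
The sum is finite. Each $c_l$ has the form $\varphi(q)$ or $\mu\varphi(q)$, with a fixed smooth $\varphi$ vanishing at $0$. Each $\Gamma_l$ is a fixed linear operator which commutes with $\pl$ and satisfies $|\Gamma_l(\hat Y)|\le C_0|\hat Y|$. By \eqref{slow} we have $|\pl^j\mu|\le CM\sigma\delta^{j-1}$ for $1\le j\le k-1$. Thus every coefficient $c$ in \eqref{res} satisfies
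\begin{equation}\label{coef}
|\pl^jc|\le CM\sigma\delta^j\quad(j\le k-2),\qquad |\pl^{k-1}c|\le C_0M|v|+CM\sigma^2\delta^{k-2}.
\end{equation}

\step{2}{Lower derivatives} The coefficients of $\cL_q$ depend on $\zeta$ only through $q$ and $q^2$. We differentiate the equation $j\le k-2$ times and integrate by parts in the first integral of \eqref{res}. This gives
\[
\cL_q\pl^jZ\prec CM\sigma\delta^j+CM\mathbf 1_{\{j=k-2\}}|v|+C\sum_{i<j}\sigma\delta^{j-i}|\pl^iZ| .
\]
Let $\omega_1$ be a weight with $|\pl\log\omega_1|\le\frac34\eps_1$. For $\delta_0$ small, Lemma~\ref{lin} applies with the weight $\omega_1\delta^{-j}$ and without the term $\mathcal S_v$. Induction on $j$ yields
\begin{equation}\label{ind}
\|\omega_1\delta^{-j}|\pl^jZ|\|\le CM\|\omega_1\sigma\|+CM\mathbf 1_{\{j=k-2\}}\|\omega_1\delta^{2-k}v\|\qquad(j\le k-2).
\end{equation}
First take $\omega_1=\sigma^{-1}\exp(-\frac{\eps_1}2\dist(\cdot,\zeta_0))$ and $j\le3$. Then the right-hand side is at most $CM$, for every $\zeta_0$. On unit intervals, $\sigma$ and $\delta$ vary by a bounded factor. The one-dimensional Sobolev embedding therefore gives
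\begin{equation}\label{Zsup}
|\pl^jZ|\le CM\sigma\delta^j\qquad(j\le2),
\end{equation}
which proves \eqref{errlow}. Next take $\omega_1=\omega\sigma\delta^{k-2}$ to obtain
\begin{equation}\label{Zmid}
\|\omega\sigma\delta^{k-2-j}|\pl^jZ|\|\le CM\big(\Pi+\delta_0\|\omega v\|\big)\qquad(j\le k-2).
\end{equation}

\step{3}{The highest derivative} Let $Z^*=\pl^{k-1}Z$. By the chain rule,
\[
\pl^{k-1}\frac q{\jq}=\frac v{\jq^3}+r_1,\qquad \pl^{k-1}\frac1{\jq}=-\frac{qv}{\jq^3}+r_2,\qquad
|\pl r_1|+|\pl r_2|\le C\sigma|v|+C\sigma^2\delta^{k-2}.
\]
We integrate by parts in the terms with $r_1,r_2$, and we use \eqref{Zsup} in the term where all derivatives fall on the coefficients of $\cL_q$. Together with \eqref{coef}, this shows $\cL_qZ^*=\mathcal S_v+F$ with
\[
F\prec(C_0+C\delta_0)M|v|+CM\sigma^2\delta^{k-2}+C\sum_{j\le k-2}\sigma\delta^{k-1-j}|\pl^jZ| .
\]
For $\delta_0$ small, Lemma~\ref{lin} and \eqref{Zmid} imply
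\begin{equation}\label{Ztop}
c\,\|\omega|Z^*|\|^2+\int\omega^2v\,\pl N(Z^*)\di\zeta\le C_0M^2\|\omega v\|^2+CM^2\Pi^2
\end{equation}
with an absolute $c>0$. Let $Z_3$ be the axial trace of the second component of $Z$. Leibniz' rule applied to $\cE=N(Z)$ gives
\[
\pl^k\cE=\pl N(Z^*)-Z_3\,\pl v+r_3,\qquad |r_3|\le C|v||\pl Z|+C\sum_{j=2}^{k-1}\sigma\delta^{k-j}|\pl^jZ| .
\]
By \eqref{Zsup}, we have $-\int\omega^2Z_3v\,\pl v=\frac12\int\pl(\omega^2Z_3)v^2\le CM\delta_0\|\omega v\|^2$. By \eqref{Zsup} and \eqref{Zmid},
\[
\|\omega r_3\|\le C\delta_0\big(\|\omega|Z^*|\|+M\Pi+M\|\omega v\|\big).
\]
For $\delta_0$ small we may thus replace $\pl N(Z^*)$ by $\pl^k\cE$ in \eqref{Ztop}, after halving $c$ and enlarging $C_0$ and $C$. The first term in \eqref{Ztop} controls the summand $j=k-1$ in \eqref{errtop}, because $\sigma\le\delta$. The other summands are controlled by \eqref{Zmid}.
\end{proof}

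\subsection{Proof of Proposition~\ref{local}}\label{sec:local}
We use the same energy structure, now in the variable $z$. Constants may depend on $L$, on the order $n$ of differentiation, and on a bound for $\|h\|_{H^4}+\|1/h\|_{L^\infty}$.

\step{1}{The stationary problem} Let $\mathsf U=(U,\mathsf P)$ be the pull-back of $(u,\mathsf p)$ under $(\xi,z)\mapsto(h(z)\xi,z)$. It lies in the space $\mathcal X$ of axisymmetric pairs in $H^1\times L^2$ on $\D\times\T_L$ with $\int U_3=0$. Let $\mathcal A_h$ be the pull-back of the form $\int_\Omega\mathsf T:\nabla\phi+\psi\diver u$. Its coefficients are polynomial in $\xi$ and smooth in $(h,q)$. We use two facts.
\begin{enumerate}[label=(\alph*)]
\item The only axisymmetric infinitesimal rigid motions are the multiples of $\ez$. Hence Korn's inequality reads $\|U\|_{H^1}\le C\|\sym\nabla u\|_{L^2}$ on $\mathcal X$.
\item Every axisymmetric $L^2$-function is the divergence of an axisymmetric field, with controlled $H^1$-norm, whose pull-back is the sum of an $H^1_0$-field and a multiple of $(\xi,0)$.
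\end{enumerate}
The constants are uniform, since both facts are stable under $C^1$-small changes of $h$, and $h$ ranges over a precompact subset of $C^1$. Thus $\mathcal A_h\colon\mathcal X\to\mathcal X^*$ is uniformly invertible. Difference quotients in $z$ and Moser's product and commutator inequalities give, by induction,
\begin{equation}\label{tame}
\sum_{j\le n}\|\pl_z^j\mathsf U\|_{\mathcal X}\le C(1+\|h\|_{H^{n+2}}).
\end{equation}
In these norms $\mathsf U$ depends smoothly on $h$, as the operator and the right-hand side do. Taking traces, we see that $\mathcal G$ is smooth from the positive functions in $H^{n+2}$ to $H^{n+1/2}$ for $n\ge2$.

\step{2}{Energy inequality} Let $n\ge4$, $v=\pl_z^nh$, $\mathsf U^*=(U^*,\mathsf P^*)=\pl_z^{n-1}\mathsf U$, and $\varpi=h\jq^{-3}$. Differentiating \eqref{weak} as in Step~3 above and using \eqref{tame}, we find for all axisymmetric $(\phi,\psi)$
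\begin{equation}\label{loclin}
\langle\mathcal A_h\mathsf U^*,(\phi,\psi)\rangle=F(\phi,\psi)-12\pi\int\varpi v\,\pl_z(\phi_r-q\phi_3)\di z,
\end{equation}
where $F$ has norm $\|F\|_*\le C(1+\|h\|_{H^n})$ on $H^1\times L^2$. The last integral vanishes for the fields in (b), so $\|\mathsf P^*\|_{L^2}\le C(\|U^*\|_{H^1}+\|F\|_*)$. Testing with $\mathsf U^*$ and using (a), we obtain
\begin{equation}\label{locen}
c\|\mathsf U^*\|_{\mathcal X}^2+\int\varpi v\,\pl_z(U^*_r-qU^*_3)\di z\le C\|F\|_*^2 .
\end{equation}
Moreover, $\pl_z^n\mathcal G(h)=\pl_z(U_r^*-qU_3^*)-U_3\pl_zv+r$ with $\|r\|_{L^2}\le C(1+\|h\|_{H^n}+\|\mathsf U^*\|_{\mathcal X})$. After an integration by parts, we conclude that $\int\varpi v\,\pl_z^n\mathcal G(h)\di z\le C(1+\|h\|_{H^n}^2)$.

\step{3}{Existence and uniqueness} For $\tau\in(0,1]$, the equation $\pl_th=\tau\pl_z^2h+\mathcal G(h)$ is semilinear parabolic by Step~1, and so it has local smooth solutions. They satisfy $|\pl_th|+|\pl_t\varpi|\le C$ and, by Step~2,
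\[
\frac{\mathrm d}{\mathrm dt}\int\big(h^2+\varpi|\pl_z^nh|^2\big)\di z\le C(1+\|h\|_{H^n}^2)
\]
uniformly in $\tau$. The case $n=4$ gives an existence time depending only on the initial bound for $\|h\|_{H^4}+\|1/h\|_{L^\infty}$. Gronwall's inequality bounds all higher norms up to this time. Letting $\tau\to0$ proves existence and the continuation criterion.

Given two smooth solutions $h,\tilde h$, the difference $\mathsf U^*=\mathsf U-\tilde{\mathsf U}$ satisfies \eqref{loclin} with $v=\pl_z(h-\tilde h)$ and $\|F\|_*\le C\|h-\tilde h\|_{H^1}$. Here the quadratic Taylor remainders are controlled by $\|v^2\|_{H^1}\le C\|v\|_{L^2}$. Since $\mathcal G(h)-\mathcal G(\tilde h)=U_r^*-qU_3^*-v\tilde U_3$, \eqref{locen} and Gronwall's inequality for $\int(h-\tilde h)^2+\varpi v^2$ give uniqueness. \qed

\section{A priori bounds for the one-dimensional problem}\label{sec:1d}

We set $p=(1+b_*)/2\in(2,2.26)$ and fix $\iota\in(0,\frac1{100}]$ such that $b_\pm:=b_*\pm2\iota\in(3,3.52)$. In this section the variable on $\T$ is called $x$, and we identify $\T$ with an interval centered at $0$. We consider positive $h\in C^1([0,t_1);C^2(\T))$ and continuous $\lambda$ satisfying
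\begin{equation}\label{pert}
\pl_th=1-\frac\lambda h+e,\qquad h(0,\cdot)=h_0,\qquad h_x(t,0)=0,\qquad \int_\T h^{-2}\di x=1 .
\end{equation}
Recall that $h_0$ has a unique nondegenerate minimum at $0$. We write
\[
m=h(t,0),\qquad w=h-m,\qquad f=h/m,\qquad \kappa=\lambda/m .
\]

\begin{proposition}[A priori estimates]\label{apriori}
There are $\eta\in(0,1)$ and $M\ge1$, depending only on $h_0$, such that every solution of \eqref{pert} with
\begin{equation}\label{esmall}
|\pl_x^je|\le\eta\,h^{1/2-jp}\qquad(j=0,1,2)
\end{equation}
satisfies on $[0,t_1)$
\begin{subequations}\label{bounds}
\begin{gather}
0<\kappa\le M,\qquad \dot m\le-1/M,\qquad m<h\le M\quad\text{for }x\ne0,\label{bounds1}\\
|h_x|\le Mh^{1-p-\iota},\qquad |x|\le Mh^{p-\iota},\qquad h_{xx}(t,0)\ge M^{-1}m^{1-2p+2\iota}.\label{bounds2}
\end{gather}
\end{subequations}
If moreover $m\to0$ as $t\to t_1$, then, locally uniformly in $y\in\R$,
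\begin{equation}\label{asym}
\kappa\to b_*^\sharp,\qquad h_{xx}(t,0)=m^{-b_*+o(1)},\qquad
f\Big(t,\ y\sqrt{2m/h_{xx}(t,0)}\Big)\to y_{b_*}^{-1}(|y|).
\end{equation}
\end{proposition}

\subsection{Auxiliary lemmas}
We will repeatedly use Chebyshev's integral inequality: multiplying a probability density by a nondecreasing factor, and normalizing, does not decrease the mean of a nondecreasing function.

\begin{lemma}[The scalar map]\label{map}
The function $B=\Phi^\sharp$ is continuous and decreasing on $[1,5)$. It has a unique fixed point $b_*\in(3,3.52)$, it is a strict contraction on $[3,3.52]$, and the iterates $B^n(1)$ are defined and converge to $b_*$.
\end{lemma}

\begin{proof}
Substituting $\tau=1/f$ in \eqref{defPhi} gives $\Phi=3/(4E)$ and $B=3/(3-4E)$. Here $E(b)$ is the mean of $\tau$ for the probability density
\[
\varrho_b(\tau)\propto\tau^{(3-b)/2}(1-\tau)^{1/2}(1+b\tau)^{b/2}\qquad\text{on }(0,1).
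\]
Since $\pl_\tau\pl_b\log\varrho_b=-\frac1{2\tau(1+b\tau)^2}<0$, the function $E$ is decreasing. Elementary integration gives
\[
E(1)=\frac{3\pi}{16},\qquad E(2)=\frac9{16},\qquad E(3)=\frac12+\frac{3\sqrt3}{8(4\pi+3\sqrt3)},\qquad E(4)=\frac12 .
\]
For $b=3$, one substitutes $\tau'=(1+3\tau)/4$. In particular $E<3/4$, so $B$ is well defined and decreasing. The density $\varrho_{14/3}$ is an increasing multiple of $\tau^{-5/6}(1-\tau)^{1/2}(1+5\tau)^2$. The first three moments of the Beta$(\frac16,\frac32)$ law are $\frac1{10},\frac7{160},\frac{91}{3520}$, and therefore
\[
E\big(\tfrac{14}3\big)\ge\frac{\frac1{10}+\frac{70}{160}+\frac{2275}{3520}}{2+\frac{175}{160}}>\frac38 .
\]
These values give
\begin{equation}\label{values}
B(1)=\tfrac4{4-\pi}<\tfrac{14}3,\quad B(\tfrac{14}3)>2,\quad B(2)=4,\quad B(4)=3,\quad B(3)=3\,\tfrac{8\pi+6\sqrt3}{8\pi+3\sqrt3}<3.52 .
\end{equation}
Thus $B$ maps $[3,3.52]$ into its interior and has a unique fixed point $b_*$. Also $3<B^4(1)<b_*$. It remains to prove the contraction property.

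Let $b\in[3,3.52]$ and $\Psi(\tau)=\int_0^\tau(E-\tau')\varrho_b(\tau')\di\tau'$. We claim that
\[
\Psi\le\frac{2E}{5-b}\,\tau(1-\tau)\varrho_b .
\]
The difference of the right and left sides vanishes at $0$ and $1$. Its derivative is $\varrho_b$ times
\[
\frac{E}{5-b}\Big((5-b)(1-\tau)-3\tau+\frac{b^2\tau(1-\tau)}{1+b\tau}\Big)-E+\tau .
\]
This function is strictly concave, vanishes at $0$, and has $\varrho_b$-mean zero. It is therefore first positive and then negative, which proves the claim. Integration by parts gives $-E'=\int_0^1\frac{\Psi}{2\tau(1+b\tau)^2}\di\tau$. By the claim and Chebyshev's inequality,
\[
-(5-b)\frac{E'}E\le\int_0^1\frac{1-\tau}{(1+b\tau)^2}\varrho_4\di\tau
=\frac3{20}\int_0^1\Big(\frac{1+4\tau}{1+b\tau}\Big)^2\tilde\varrho\di\tau\le\frac{15}{(6+b)^2}.
\]
Here $\tilde\varrho$ is the Beta$(\frac12,\frac52)$ density, which has mean $\frac16$. The last step is Jensen's inequality, as the squared quotient is concave in $\tau$. We conclude that
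\[
|B'|=B(B-1)\frac{|E'|}E\le\frac{15\cdot3.52\cdot2.52}{1.48\cdot9.52^2}<\frac{133.1}{134.1}<1. \qedhere
\]
\end{proof}

We describe the shape of the neck by $R=2w/(xh_x)$. If $|x|$ is proportional to $y_b(f)$, then $R$ equals
\[
R_b(f):=2(f-1)\frac{y_b'(f)}{y_b(f)}=\frac{(1+b)f}{f+b}.
\]
Differentiating the constraint in \eqref{pert} gives
\begin{equation}\label{kappa}
\kappa=Q\Big(1+\frac{\int h^{-3}e\di x}{\int h^{-3}\di x}\Big),\qquad Q:=\frac{\int f^{-3}\di x}{\int f^{-4}\di x}.
\end{equation}

\begin{lemma}[From the shape to the tension]\label{quot}
Given $b\in[1,5)$ and $\theta>0$, there is $\vartheta\in(0,\frac12)$, and for every $c_1>0$ there is $m_0>0$, with the following property. Let $h\in C^1(\T)$ be positive with $m=h(0)\le m_0$. Assume that, for some $x_0\ge c_1$, we have $xh_x>0$ for $0<|x|\le x_0$ and $h\ge c_1$ for $|x|\ge x_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
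\item If $R\ge(1-\vartheta)R_b(f)$ for $0<|x|\le x_0$, then $Q\ge\Phi(b)-\theta$.
\item If $R\le(1+\vartheta)R_b(f)$ for $0<|x|\le x_0$ and $h\le1/c_1$ on $\T$, then $Q\le\Phi(b)+\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\vartheta$ such that $(1+\vartheta)(1+b)<6$ and such that replacing $y_b$ by $y_b^{1\pm\vartheta}$ changes $\Phi(b)$ by at most $\theta/2$. Let $\chi(\varphi)$ be the length of $\{x\in(0,x_0):f(x)<\varphi\}$, and let $F=f(x_0)\ge c_1/m$. Then
\[
\int_0^{x_0}f^{-n}\di x=n\int_1^\infty\varphi^{-n-1}\chi\di\varphi,\qquad (\log\chi)'=\frac R{2(\varphi-1)}\quad\text{on }(1,F).
\]
The interval $(-x_0,0)$ is treated in the same way.

In case (i), let $y=y_b^{1-\vartheta}$. Then $\chi/y$ is nondecreasing on $(1,F)$, so
\[
\frac{\int_1^\infty\varphi^{-4}\chi}{\int_1^\infty\varphi^{-5}\chi}\ge
\frac{\int_1^F\varphi^{-4}\chi}{\int_1^F\varphi^{-5}\chi}\ge
\frac{\int_1^F\varphi^{-4}y}{\int_1^F\varphi^{-5}y}\ge\frac43(\Phi(b)-\theta)
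\]
for $m_0$ small. On $\{|x|\ge x_0\}$ we have $f\ge c_1/m\ge\Phi(b)$, and (i) follows.

In case (ii), let $y=y_b^{1+\vartheta}$. Now $\chi/y$ is nonincreasing on all of $(1,\infty)$. Hence the quotient of the integrals over $(0,x_0)$ is at most $\Phi(b)+\theta/2$. The set $\{|x|\ge x_0\}$ adds at most $Cm^3$ to the numerator of $Q$. The denominator is at least $\chi(2)/16\ge x_0y(2)/(16y(F))\ge cm^{(1+\vartheta)(1+b)/2}$. This exponent is less than $3$, which proves (ii).
\end{proof}

\subsection{Monotone quantities and asymptotics}
Suppose that $\kappa>1$ and that $h_x/x>0$ on $[-x_0,x_0]$, where the value at $0$ is $h_{xx}(t,0)$. We define
\[
\beta=\kappa^\sharp,\qquad d_b=\kappa-b(\kappa-1)=(\kappa-1)(\beta-b),\qquad
r(t)=\sup_{0<|x|\le x_0}\Big(\frac{|e|}h+\frac{|e_x|}{|h_x|}\Big).
\]
By Cauchy's mean value theorem, $|e-e(t,0)|\le rw$ on $[-x_0,x_0]$. There, \eqref{pert} gives
\begin{equation}\label{basic}
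\pl_t\log w=\frac\kappa h+O(r),\qquad \pl_t\log|h_x|=\frac\kappa{hf}+O(r),\qquad
\pl_tf=\frac{f-1}h\big(\kappa+(\kappa-1)f\big)+O(rf).
\end{equation}
For $b\in[1,5)$ let $S_b=w(h+bm)^b/x^2$, extended continuously to $x=0$. Since $(\log R_b)'=\frac b{f(f+b)}$, we obtain
\begin{equation}\label{mono}
\pl_t\log\frac R{R_b(f)}=\frac{f-1}{h(f+b)}\,d_b+O(r),\qquad
\pl_t\log S_b=\frac{1+b}{h+bm}\,d_b+O(r).
\end{equation}
All implicit constants are absolute. Both main terms have the sign of $\beta(t)-b$. Note also that $R/R_b(f)\to1$ as $x\to0$ at each fixed time.

\begin{lemma}[Convergence to the self-similar regime]\label{conv}
Let $h$ solve \eqref{pert} with $t_1\le\infty$ and $|e|\le h^{1/2}$. Assume that on some interval $[t_0,t_1)$ we have $\kappa>1$, $h_x/x>0$ on $[-x_0,x_0]$, and $w\ge c>0$ for $|x|\ge x_0$. Assume further that $\int_{t_0}^{t_1}r<\infty$, and that $m\to0$ and $\kappa/Q\to1$ as $t\to t_1$. Then $t_1<\infty$ and \eqref{asym} holds.
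\end{lemma}

\begin{proof}
\step{1}{The tension} By \eqref{basic}, $w$ stays bounded away from zero outside any neighborhood of $x=0$. Suppose that $\beta\ge b$ near $t_1$, where $b\in[1,5)$. Given $\theta>0$, take $\vartheta$ from Lemma~\ref{quot}. Choose $t'$ so close to $t_1$ that $\beta\ge b$ on $[t',t_1)$ and that the errors in \eqref{mono} have integral at most $\vartheta/4$ there. Then choose $x_1\le x_0$ with $|\log(R/R_b(f))|\le\vartheta/4$ for $|x|\le x_1$ at time $t'$. By \eqref{mono}, $R\ge(1-\vartheta)R_b(f)$ for $|x|\le x_1$ and all $t\ge t'$. Lemma~\ref{quot}(i) gives $\liminf\kappa\ge\Phi(b)-\theta$. Thus
\begin{equation}\label{it1}
\beta\ge b\text{ near }t_1\quad\Longrightarrow\quad\limsup_{t\to t_1}\beta\le B(b).
\end{equation}
This applies to $b=1$. Hence $\liminf\kappa>1$, and $\dot m=1-\kappa+e(t,0)$ is eventually below a negative constant. It follows that $t_1<\infty$. As $\pl_th\le1+h^{1/2}$, the function $h$ is bounded. The same argument with Lemma~\ref{quot}(ii) now shows, for $b<5$,
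\begin{equation}\label{it2}
\beta\le b\text{ near }t_1\quad\Longrightarrow\quad\liminf_{t\to t_1}\beta\ge B(b).
\end{equation}
Alternating \eqref{it1} and \eqref{it2} and using the continuity of $B$, we get $B^{2n}(1)\le\liminf\beta\le\limsup\beta\le B^{2n+1}(1)$ for all $n$. By Lemma~\ref{map}, $\beta\to b_*$.

\step{2}{The profile} Let $1<b_1<b_*<b_2<5$. Near $t_1$ we have $d_{b_2}<0<d_{b_1}$. The second identity in \eqref{mono}, at $x=0$, gives $cm^{-b_1}\le h_{xx}(t,0)\le Cm^{-b_2}$. This proves the second claim in \eqref{asym}. Writing $x=y\sqrt{2m/h_{xx}(t,0)}$, we have
\[
\frac{S_b(t,x)}{S_b(t,0)}=\frac{y_b(f)^2}{y^2},\qquad
\pl_t\log\frac{S_b(t,x)}{S_b(t,0)}=-\frac{f-1}{h+bm}\,d_b+O(r),
\]
where the derivative is taken at fixed $x$. Given $\theta>0$, we choose $t'$ and $x_1$ as in Step~1 and obtain
\[
y_{b_1}(f)\le(1+\theta)|y|,\qquad y_{b_2}(f)\ge(1-\theta)|y|\qquad\text{for }|x|\le x_1,\ t\ge t'.
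\]
Since $m/h_{xx}(t,0)\to0$, this eventually covers any bounded set of $y$. Letting $\theta\to0$ and $b_1,b_2\to b_*$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{apriori}}
We first treat $e=0$. We then follow that solution until the tension is close to its limit, and show that it remains close under the perturbation.

\step{1}{The unperturbed solution} For $e=0$, \eqref{pert} is an ordinary differential equation in $C^2(\T)$ with $\lambda=\int h^{-3}/\int h^{-4}$. Let $\bar h$ be its maximal positive solution, defined on $[0,\bar T)$. We mark the associated quantities by a bar. The signs of $\bar w$, $\bar h_x$ and $\bar h_{xx}(t,0)$ are preserved, as these functions solve linear homogeneous equations in $t$. Hence $\bar m=\min\bar h$, $\bar\kappa>1$, $\bar m$ decreases, and
\[
\pl_t\bar w\ge\frac{\bar w}{\bar w+\bar m(0)} .
\]
Suppose $\inf\bar m>0$. Since $\pl_t\bar h\le1$, and the equations for $\bar h_x$ and $\bar h_{xx}$ are successively linear, we get $\bar T=\infty$. Then $\bar w\to\infty$ for every $x\ne0$, and $\int\bar h^{-2}\to0$ by dominated convergence. This contradicts the constraint. So $\bar m\to0$, and Lemma~\ref{conv} gives $\bar T<\infty$ and $\bar\kappa\to b_*^\sharp$.

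\step{2}{Choice of the parameters} Let $J=(b_+^\sharp,b_-^\sharp)\subset(\frac43,\frac32)$. Lemma~\ref{map} gives $b_-<B(b_+)<B(b_-)<b_+$. We can therefore fix $\theta>0$ with
\begin{equation}\label{trap}
[\Phi(b_-)-2\theta,\ \Phi(b_+)+2\theta]\subset J .
\end{equation}
Let $\vartheta$ be admissible in Lemma~\ref{quot} for both $b_\pm$. Choose $t_0$ with $\bar\kappa\in J$ on $[t_0,\bar T)$. Then choose $x_0$ such that $\bar h_{xx}>0$ and $|\log(\bar R/R_{b_\pm}(\bar f))|\le\vartheta/8$ on $[-x_0,x_0]$ at time $t_0$.

Let $h$ satisfy \eqref{pert} and \eqref{esmall}. By \eqref{kappa} and Gronwall's inequality, for each $t_2<\bar T$ and $\eta$ small,
\begin{equation}\label{close}
\|h-\bar h\|_{C^2(\T)}+|\kappa-\bar\kappa|\le C(t_2)\eta\qquad\text{on }[0,t_2]\cap[0,t_1).
\end{equation}
As long as $\kappa$ stays in $J$ after $t_0$, we have $\dot m\le-\frac14$ for $\eta$ small, and $\pl_th\le1+h^{1/2}$. The length of this time interval, and $h$ on it, are thus bounded by a constant $C_1=C_1(h_0)$. Fix $c_1\le\min\{x_0,1/C_1\}$ with $\bar w(t_0,x)\ge3c_1$ for $|x|\ge x_0$. Take $m_0$ from Lemma~\ref{quot}, and fix $t_2\in(t_0,\bar T)$ with $\bar m(t_2)<m_0$.

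Both $h_x$ and $\bar h_x$ vanish at $0$, so \eqref{close} also controls the differences of $w/x^2$ and of $h_x/x$. For $\eta$ small, this proves \eqref{bounds} up to time $t_2$. It also gives $|\log(R/R_{b_\pm}(f))|\le\vartheta/4$ on $[-x_0,x_0]$ at time $t_0$. We may thus assume $t_1>t_2$.

\step{3}{Trapping} Let $[t_0,t_3)\subset[t_0,t_1)$ be the maximal interval on which
\begin{equation}\label{boot1}
\kappa\in J,\qquad h_x/x>0\ \text{ on }[-x_0,x_0],\qquad \int_{t_0}^tr<\eta^{1/2}.
\end{equation}
On this interval $d_{b_+}<0<d_{b_-}$. For $\eta$ small and $|x|\le x_0$, \eqref{mono} yields
\begin{equation}\label{shape}
(1-\vartheta)R_{b_-}(f)\le R\le(1+\vartheta)R_{b_+}(f),\qquad wh^{b_-}\ge cx^2,\qquad wh^{b_+}\le Cx^2 .
\end{equation}
In particular, $|h_x|$ is comparable to $w/|x|$. As $1+b_\pm=2(p\pm\iota)$, we obtain \eqref{bounds2} on $[-x_0,x_0]$, together with
\[
|h_x|\ge c|x|m^{-b_-}\ \text{ if }h\le2m,\qquad |h_x|\ge ch^{1-p+\iota}\ \text{ if }h\ge2m .
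\]
By \eqref{pert} we have $e_x(t,0)=0$, so \eqref{esmall} gives $|e_x|\le\eta\min\{|x|m^{1/2-2p},h^{1/2-p}\}$. Consequently $r\le C\eta m^{-1/2-2\iota}$. Since $\dot m\le-\frac14$, it follows that $\int_{t_0}^{t_3}r\le C\eta$.

For $|x|\ge x_0$ we have $\pl_tw\ge-C\eta$ as long as $w>0$, and hence $w\ge c_1$. The equation $\pl_th_x=\lambda h_x/h^2+e_x$ then bounds $h_x$ there. This proves \eqref{bounds} on $[t_0,t_3)$.

Finally, $\kappa$ stays in a compact subset of $J$. For $t\le t_2$ this follows from \eqref{close}. For $t\ge t_2$ we have $m\le m_0$, and it follows from \eqref{shape}, Lemma~\ref{quot}, \eqref{trap}, and $|\kappa/Q-1|\le C\eta$. Thus, for $\eta$ small, none of the conditions \eqref{boot1} can fail at a time $t_3<t_1$. We conclude that $t_3=t_1$.

\step{4}{Asymptotics} Let $m\to0$. By \eqref{bounds2} we have $h\le2m$ for $|x|\le cm^{p+\iota}$, so $\int h^{-3}\to\infty$. H\"older's inequality gives $\int h^{-3}|e|\le C(\int h^{-3})^{5/6}$. Hence $\kappa/Q\to1$ by \eqref{kappa}, and Lemma~\ref{conv} yields \eqref{asym}. \qed

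\section{Passage to the singular time}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $h$ be the maximal solution on $[0,T)$, written in the variables $(t,s)$ of \eqref{lagr}. Let $\eta,M$ be given by Proposition~\ref{apriori}. We will choose an integer $k\ge6$, then a large number $A$, and finally $\eps_0$. Steps~1--4 form a continuity argument, and Step~5 draws the conclusions.

\step{1}{The bootstrap assumptions} Near $t=0$ there is a smooth curve $s_*(t)$ with $s_*(0)=0$ along which $h_s=0$ and $h_{ss}>0$. By \eqref{lagr}, $\dot s_*=-\cE_s/h_{ss}$ on this curve. In the variable $x=s-s_*(t)$, the radius solves \eqref{pert} with
\begin{equation}\label{shift}
e=\cE+\dot s_*h_s .
\end{equation}
Let $m(t)=h(t,s_*(t))$ and $v=\pl^{k-1}q=\pl^k\log h$. We define
\[
\rho=h+3Mm,\qquad \sigma=\eps h^3\rho^{-p-\iota},\qquad \delta=A\eps h^3\rho^{-p-5\iota},\qquad
\cH=\int\Big(\frac v{\sigma\delta^{k-1}}\Big)^2\delta\di\zeta .
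\]
Since $\mathrm d\zeta=\mathrm ds/(\eps h^3)$, we have
\begin{equation}\label{Hs}
\cH=A^{3-2k}\int_\T\big((\eps h^3)^{-k}v\big)^2\rho^n\di s,\qquad n=2(p+\iota)+(2k-3)(p+5\iota)\ge2k .
\end{equation}
At $t=0$ the integral does not depend on $\eps$, so $\cH(0)\le\frac14$ for $A$ large. Let $[0,t_1)\subset[0,T)$ be the maximal interval on which the curve $s_*$ exists, $e$ satisfies \eqref{esmall}, and $\cH\le1$. We check in Step~4 that $t_1>0$. On this interval \eqref{bounds} holds, and in particular $h\le\rho\le4Mh\le4M^2$.

\step{2}{Slenderness} For $A$ large we have $\sigma\le\delta$ and $\int\delta\di\zeta\ge1$. Moreover, $\delta\le A\eps M$ and $\Lambda\ge1/(\eps M)$. By \eqref{bounds2}, there is $M'=M'(M)\ge1$ with
\[
|q|=\eps h^2|h_s|\le M'\sigma,\qquad |\pl\log\sigma|,\ |\pl\log\delta|\le3|q|\le3M'\delta .
\]
Consider the interval of length $1/(6M'\delta(\zeta_0))$ centered at a point $\zeta_0$. On it, $\sigma$ and $\delta$ differ from their values at $\zeta_0$ by at most a factor two. It is shorter than $\T_\Lambda$, because $\int\delta\di\zeta\ge1$. We rescale it to unit length and use the inequality $\|q\|_{C^{k-2}}\le C(\|q\|_{L^\infty}+\|q^{(k-1)}\|_{L^2})$ together with $\cH\le1$. This gives
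\begin{equation}\label{qj}
|\pl^jq|\le K\sigma\delta^j\qquad(0\le j\le k-2),
\end{equation}
where $K$ depends only on $k$ and $M$. After enlarging $K$, \eqref{slow} holds for the weight
\[
\omega=(\delta/h)^{1/2}\sigma^{-1}\delta^{1-k}.
\]
Also $0<\lambda/h\le\kappa\le M$. Hence Proposition~\ref{error} applies if $\eps$ is small in terms of $k,M,A$. In particular we may assume $|\cE|\le1$. Then \eqref{lagr} and \eqref{bounds1} give, at fixed $s$,
\begin{equation}\label{rho}
\pl_t\rho\le2-3=-1 .
\end{equation}

\step{3}{The energy estimate} In this step $C$ depends on $k$ and $h_0$, but not on $A$ or $\eps$. Let $g=\log h$ and $\dot g=\pl_tg=h^{-1}(1+\cE)-\lambda h^{-2}$. From $\pl=\eps h^3\pl_s$ we get $\pl_t\pl=\pl\pl_t+3\dot g\pl$. Therefore, with combinatorial constants $c_{k,j}$,
\[
\pl_tv-3k\dot gv=\pl^k\dot g+\sum_{j=1}^{k-1}c_{k,j}\,\pl^{k-j}g\ \pl^j\dot g .
\]
By \eqref{qj}, $|\pl^jg|\le K\sigma\delta^{j-1}$ for $1\le j\le k-1$. A product of at least two such factors, of total order $k$, is thus bounded by $C\sigma^2\delta^{k-2}$. Leibniz' rule yields
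\begin{gather*}
h(\pl_tv-3k\dot gv)=\pl^k\cE+\Big(\frac{2\lambda}h-1-\cE\Big)v+r_4,\\
|r_4|\le C\sigma^2\delta^{k-2}+C\delta\sum_{j=1}^{k-1}\sigma\delta^{k-2-j}|\pl^j\cE| .
\end{gather*}
We differentiate \eqref{Hs} and use \eqref{rho} and $\rho\le4Mh$ to find
\begin{align*}
\frac12\dot\cH&=\frac n2\int\frac{h\,\pl_t\rho}\rho\,\omega^2v^2\di\zeta+\int\omega^2v\,h(\pl_tv-3k\dot gv)\di\zeta\\
&\le\Big(2M+3-\frac k{4M}\Big)\|\omega v\|^2+\int\omega^2v\,\pl^k\cE\di\zeta+\|\omega r_4\|^2 .
\end{align*}
The sum in the bound for $r_4$ carries the factor $\delta\le A\eps M$. For $\eps$ small it is absorbed by the sum in \eqref{errtop}, and we arrive at
\[
\frac12\dot\cH\le\Big(C_0M^2+2M+3-\frac k{4M}\Big)\|\omega v\|^2+C\Pi^2 .
\]
We now fix $k\ge4M(C_0M^2+2M+3)$, which is possible because $C_0$ is absolute. For the last term, \eqref{bounds} gives
\[
\Pi^2=\int\frac{\sigma^2}{\delta h}\di\zeta=\frac1A\int_\T\frac{\rho^{-p+3\iota}}h\di s
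\le\frac{m^{\iota-1}}A\int_\T h^{-p+2\iota}\di s\le\frac CA\,m^{\iota-1}.
\]
Indeed, $h^{-p+2\iota}\le C|x|^{-(p-2\iota)/(p-\iota)}$ is integrable. Since $\dot m\le-1/M$, we have $\int_0^{t_1}m^{\iota-1}\di t\le C$. We can thus fix $A$ so large that
\begin{equation}\label{Himp}
\cH\le\frac14+\frac CA\le\frac12\qquad\text{on }[0,t_1).
\end{equation}

\step{4}{Closing the argument} From now on $C$ may also depend on $A$. Converting \eqref{errlow} and \eqref{qj} into derivatives with respect to $s$, we obtain for $j=0,1,2$
\[
|\pl_s^j\cE|\le C\eps h^{3-p-\iota-j(p+5\iota)},\qquad |\pl_s^{j+1}h|\le Ch^{1-(j+1)(p+5\iota)} .
\]
With the last bound in \eqref{bounds2}, this gives
\begin{equation}\label{sdot}
|\dot s_*|\le C\eps m^{2-8\iota}.
\end{equation}
We insert these estimates in \eqref{shift}. Since $m\le h\le M$ and $3-p-23\iota>\frac12$, we get
\begin{equation}\label{eimp}
|\pl_s^je|\le C\eps h^{3-p-23\iota-jp}\le\frac\eta2\,h^{1/2-jp}\qquad(j=0,1,2)
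\end{equation}
for $\eps\le\eps_0$ and $\eps_0$ small.

We verify that \eqref{eimp} holds at $t=0$ without any assumption. The bounds on $h_0$ used above are valid, as Proposition~\ref{apriori} applies to $\bar h$. Only a bound for $\lambda(0)$ is missing. The smallness condition in Proposition~\ref{error} does not involve $\lambda$, so \eqref{errlow} gives $|\cE|\le C\eps(1+|\lambda|)$ at $t=0$. The identity $\lambda\int h^{-4}=\int h^{-3}(1+\cE)$, which follows from \eqref{lagr}, then yields $|\lambda(0)|\le C$ for small $\eps$. Thus \eqref{eimp} holds initially, and $t_1>0$.

If $t_1<T$, then \eqref{sdot} and \eqref{bounds2} allow us to continue $s_*$ beyond $t_1$ by the implicit function theorem. The improved bounds \eqref{Himp} and \eqref{eimp} then contradict the maximality of $t_1$. Hence $t_1=T$.

\step{5}{Conclusion} As $\dot m\le-1/M$, the lifespan $T$ is finite. If $m$ did not tend to zero, \eqref{qj} would bound $\|h\|_{H^4}+\|1/h\|_{L^\infty}$ in the variable $z$, contradicting Proposition~\ref{local}. So $m\to0$, and \eqref{asym} holds. In particular,
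\[
\dot m=1-\kappa+e(t,0)\to1-b_*^\sharp=-\frac1{b_*-1}.
\]
After restoring $\nu$ and $\gamma$, this proves (ii).

By \eqref{lagr}, we have $z-z_*=\eps^{-1}\int_0^xh^{-2}$, and $\pl_z^2h=\eps^2m^4h_{xx}$ at the minimum. Hence $\ell=m^{(b_*-3)/2+o(1)}$. Moreover, with $y$ as in \eqref{asym},
\[
\frac{z-z_*}\ell=\int_0^yf^{-2}\di y'\to\int_0^y\big(y_{b_*}^{-1}(|y'|)\big)^{-2}\di y'
\]
locally uniformly. The limit is an increasing homeomorphism of $\R$, since $y_{b_*}(f)$ grows like $f^p$ with $p>2$. The inverse functions therefore also converge locally uniformly, and (iii) follows.

It remains to prove (i). The claims for $t<T$ follow from \eqref{bounds} and $|q|\le M'\sigma\le C\eps$. By \eqref{pert}, the radius as a function of $x$ has a bounded time derivative, so it converges uniformly as $t\to T$. The limit vanishes only at $x=0$, by \eqref{bounds2}. As $p-\iota>2$, the bound $h^{-2}\le C|x|^{-2/(p-\iota)}$ is integrable. Hence the maps $x\mapsto z-z_*(t)$ converge uniformly to a homeomorphism from $\T$ onto $\T_{1/\eps}$. Thus $h(t,z_*(t)+\cdot)$ converges uniformly to a Lipschitz function with exactly one zero.

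Finally, we have $\dot z_*=\bar u+\dot s_*/(\eps m^2)$. For $p'\in(2,p-\iota)$, the normalization $\int\bar u\di z=0$ and the bound $|a|\le C$ give
\[
|\bar u|\le\int|a|\di\zeta\le\frac C\eps\int_\T h^{-3}\di s\le\frac C\eps\,m^{p'-3}.
\]
Together with \eqref{sdot} and $\dot m\le-1/M$, this shows that $\dot z_*$ is integrable on $(0,T)$. So $z_*(t)$ converges, and the proof is complete.
\end{proof}

\end{document}
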